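# Weighted Flow Time Scheduling with Stochastic Processing Times

Claude

*Autonomous unpublished manuscript*

## Abstract

We study preemptive online scheduling on one machine to minimize weighted flow time, when each job reveals only the probability distribution of its processing time. Release times are adversarial. Processing times are independent and have arbitrary distributions on the positive integers.

We give a deterministic algorithm whose expected cost is $O(\log W)$ times that of the best adaptive policy, even if that policy knows all future arrivals. Here $W$ is the ratio of the largest weight to the smallest. The bound does not depend on the distributions, and it matches the best published bound in terms of $W$ for exactly known processing times. In contrast, guarantees based on point predictions must grow linearly with the worst prediction error, and the Gittins index policy has an unbounded ratio.

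## 1 Introduction

The *flow time* of a job is the time between its release and its completion. On one machine with preemption, total flow time is minimized by always running the job with the shortest remaining processing time [18]. The weighted objective is harder. Bansal and Dhamdhere [5] gave an $O(\log W)$-competitive algorithm, and some dependence on $W$ is unavoidable [4, 13].

These algorithms need exact processing times. Azar, Leonardi and Touitou [1] asked whether their guarantees survive when processing times are uncertain. In their model, every job has a prediction that is correct up to a factor $\mu$, called the *distortion*. Among other bounds, they proved a ratio of $O(\mu^2\log W)$. A loss of $\Omega(\mu)$ is necessary in that model, even without weights [2]. Since $\mu$ is a maximum over all jobs, one outlier can make the guarantee useless. If prediction errors are random and unbounded, then $\mu$ tends to infinity with the length of the input.

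**Distributions in Place of Distortion.** Stochastic scheduling and queueing theory describe uncertainty differently. Each job comes with a distribution, and its processing time becomes known only when it completes. An algorithm is compared with the best policy that has the same information about each job [15]. This choice of benchmark is needed: against a schedule that knows the realizations, even independent exponential processing times force a ratio of $\Omega(\log n)$ for $n$ jobs [17].

Under Poisson arrivals, the Gittins index policy is optimal [19]. Under arbitrary arrivals, a constant ratio is known for weighted *completion* time [16]. That result gives no bound for flow time, because the sum of the release times can dominate the objective. We therefore ask whether weighted flow time admits a guarantee that depends only on the weights, for all distributions and all arrival sequences.

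### 1.1 Our Results

We answer this question positively. Throughout, $O(\log x)$ means $O(1+\log x)$.

1. We give a deterministic online algorithm that is $O(\log\min\{W,n\})$-competitive for stochastic weighted flow time (Theorem 3.1). It uses no extra speed, needs no moment or hazard-rate assumption, and does not know $W$ or $n$.
2. We show that the Gittins index policy has an unbounded ratio, even with unit weights and with every processing time known up to a constant factor (Theorem B.1).

Known processing times are a special case of our model. Any asymptotic improvement of the dependence on $W$ would therefore also improve on [5].

The guarantee bounds the expected pending weight at every time. By conditioning on the arrivals, it also bounds the mean holding cost of a single-server queue at any load, for any arrival process independent of the realized processing times. It covers noisy predictions with a known error law as well: one takes the distribution of each job conditioned on its prediction. The errors may be unbounded.

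**Paper Structure.** Section 2 defines the model. Section 3 presents and analyzes the algorithm, using three lemmas that are proved in Appendix A. Section 4 lists open problems, and Appendix B treats the Gittins policy.

### 1.2 Our Techniques

We take the outer framework from Bansal and Dhamdhere [5]. There is one stack for each weight class, the highest stack is served, and the analysis considers the volume under a horizontal bar. We also keep waiting jobs as a counterweight to nearly finished ones, as in [1, 7].

In that framework, a large new job replaces a small old job under the bar, and the old job is then completed. The exchange is safe because the new job is certainly larger. With distributions there is no such certainty. We instead give the old job a fixed time budget and leave it under the bar if it survives. The difficulty is to keep the survivors from accumulating. A small failure probability does not suffice on its own: the number of exchanges is unbounded, and their outcomes affect which jobs are still present later.

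**Hiding the survivors.** We store survivors in a structure called a *bag*, which conceals most of their completions from the scheduling rule. We prove that, conditioned on *any* history seen by that rule, a bag has $O(1)$ unfinished jobs in expectation. The feedback between random outcomes and later decisions then needs no further analysis.

**Bounding the height.** Any single bar may fail, either because the benchmark keeps the right jobs pending or because some waiting jobs are unexpectedly short. We therefore consider all bars at once. A rising sun argument bounds the measure of bars that fail for the first reason. In expectation, at most half of the bars fail for the second. No union bound over weight classes is needed, so only one factor of $\log W$ is lost.

### 1.3 Related Work

For known processing times, Chekuri, Khanna and Zhu [8] gave the first polylogarithmic ratio for weighted flow time. Azar and Touitou [3] obtained ratios logarithmic in the range of processing times or densities. Bansal and Chan [4] proved a deterministic lower bound of $\Omega(\sqrt{\log W/\log\log W})$. Lindermayr [13] proved a randomized lower bound of $\Omega(\log\log W)$. Both apply to our model.

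For unweighted flow time with predictions, the bound of [1] was improved to $O(\mu\log\mu)$ in [2] and to $O(\mu)$ in [11]. Other unweighted models reveal information during execution [9, 10, 14]. Our division of a job into intervals in Proposition 3.9 resembles the use of operations and chunks in [14]. With no information on processing times, the randomized unweighted ratio is $\Theta(\log n)$ [6, 17].

In queueing theory, Hong and Scully [12] bound the additive suboptimality of the Gittins policy under renewal arrivals. We know of no published ratio for stochastic weighted flow time under arbitrary arrivals that depends only on $W$.

## 2 Preliminaries

**The Scheduling Problem.** Time is discrete. Job $j$ has an integer release time $r_j\ge0$, a weight $w_j>0$ and an integer processing time $p_j\ge1$. In each time step the machine processes at most one job.

Let $e_j(t)$ be the processing that $j$ receives before time $t$. Its *remaining volume* is $p_j-e_j(t)$. Let $Q(t)$ be the set of jobs released by $t$ that have positive remaining volume. The weighted flow time equals $\sum_t w(Q(t))$, where $w(\cdot)$ denotes total weight.

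**The Stochastic Model.** An instance fixes the release times, the weights and the distributions of the independent variables $p_j$. An online algorithm learns the weight and distribution of $j$ at time $r_j$.

A *policy* knows the whole instance and may be randomized, but it learns about the realizations only by observing completions. We fix an arbitrary policy as the benchmark and mark its quantities with a star, as in $Q^*(t)$ and $e_j^*(t)$. An algorithm is *$\alpha$-competitive* if its expected cost is at most $\alpha$ times that of every policy.

**Notation.** For a nonnegative integer random variable $X$, let
$$q(X)=\min\{k\ge0:\Pr[X\le k]\ge 1/8\}.$$
Then
$$\Pr[X<q(X)]<1/8,\qquad \Pr[X>q(X)]\le 7/8. \tag{1}$$

Let $R_j(e)$ be this quantile for $p_j-e$ conditioned on $p_j>e$. The function $e+R_j(e)$ is nondecreasing, because $\Pr[p_j\le k\mid p_j>e]$ is nonincreasing in $e$.

The algorithm keeps a *record* $c_j\le e_j$ of the processing of each job, initially zero. We call $Y_j=p_j-c_j$ the *recorded volume*. Under the *nominal law*, the $Y_j$ are independent, and $Y_j$ is distributed as $p_j-c_j$ conditioned on $p_j>c_j$. For a set $G$ of jobs, define
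$$R(G)=q\Big(\sum_{j\in G}Y_j\Big)\quad\text{under the nominal law}.$$
This integer is monotone in $G$, and $R(\emptyset)=0$. We write $R(j)=R(\{j\})=R_j(c_j)$.

## 3 Stochastic Weighted Flow Time

This section proves our main theorem.

**Theorem 3.1.** *There is a deterministic online algorithm such that, for every instance, every policy and every time $t$,*
$$\mathbb E[w(Q(t))]\le O(\log\min\{W,n\})\cdot\mathbb E[w(Q^*(t))].$$
*In particular, the algorithm is $O(\log\min\{W,n\})$-competitive.*

We round all weights up to powers of two, which loses a factor of at most two.

### 3.1 Bags

To *retire* a finished job is to delete it and disclose its processing time to the scheduling rule. Outside bags, records are exact and jobs are retired as soon as they finish. Inside a bag, a finished job may remain listed.

A *bag* is a list $(g_1,\dots,g_m)$ of jobs. We call $g_1$ the *front* and the other jobs the *rear*. The *credit* of the bag is
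$$T=\sum_i(e_{g_i}-c_{g_i}).$$
Its remaining volume is thus $\sum_iY_{g_i}-T$. A bag can use a time step in two ways.

- A **secret step** processes the last unfinished job among $g_1,\dots,g_{m-1}$, or $g_m$ if there is none. No record changes, so $T$ grows by one.
- An **open step** processes $g_1$ if $e_{g_1}=c_{g_1}$, and otherwise the last unfinished job in the list. In both cases it increases $c_{g_1}$ by one, so $T$ is unchanged.

A bag also keeps a sequence of *due* steps. The following two operations are used only when no step is due.

- **Append$(j)$** adds $j$ at the end of the list. With $b_j=\lfloor R(j)/8\rfloor$, it makes $b_j$ secret steps due, followed by $b_j$ open steps. These steps form the *flush of $j$*.
- **Drain** performs an open step, unless it has already performed $T$ of them since the list last changed. In that case it *extracts* the front: it sets $c_{g_1}=e_{g_1}$ and takes $g_1$ out of the bag. In particular, extraction is immediate if $T=0$.

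After every step or operation, the following rules are applied in order.

- **(C1)** If $c_{g_1}=p_{g_1}$, retire $g_1$.
- **(C2)** If all listed jobs are finished, retire them and cancel all due steps.
- **(C3)** If exactly one job is listed, add $T$ to its record and cancel all due steps.

Hence a nonempty bag contains an unfinished job, and $T=0$ whenever $m\le1$. The record of a rear job never changes. The algorithm will maintain the following condition:
$$\text{when } j \text{ is appended,}\quad R(j)\ge 8R(\text{rear of the bag}). \tag{2}$$

**Lemma 3.2.** *Under condition (2), a bag has the following properties.*

1. *If $m\ge2$, then $T\le R(g_m)/7$.*
2. *Just before an extraction, some rear job is unfinished if and only if $\sum_{i\ge2}Y_{g_i}>T$. In that case the record of the front is already exact. In either case the front is unfinished.*
3. *Consider one stay of a job $j$ in the bag. If $j$ and all jobs appended during this stay have $R$-value at most $\rho$ when appended, then $j$ receives at most $\rho$ units of processing during the stay.*

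The proof appears in Appendix A.

### 3.2 The Algorithm

For each weight $w$ there is a *bin*, which is a stack of *positions* numbered $1,2,\dots$ from the bottom. Position $y$ has *height* $yw$. Each position has a bag, a *seat* and a *desk*. The seat and the desk hold at most one job each.

A job displaced from seat $y$ waits on a higher desk until it is appended to bag $y$. During this wait it is the *guest of $y$*, and $y$ is *locked*. Every other job on a desk is *free*.

**Definition 3.3 (value and level).** If $y$ is locked, let $G_y$ contain only the job on seat $y$. Otherwise, let $G_y$ consist of that job, if there is one, and the rear of bag $y$. The *value* of $y$ is $v(y)=R(G_y)$. The *level* of a position $z$ is $\min_{y<z}v(y)$, taken within its bin. Position $1$ has level $\infty$.

A free job may run only if it is not much larger than the value of any lower position. Otherwise it moves down.

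> **Algorithm 1.**
>
> **Upon the release of $j$:** create a new top position in the bin of $w_j$, and place $j$ on its desk as a free job.
>
> **At each time, after the releases:** repeat the following until a time step is used or no position remains. *Serve* a position $z$ of maximum height, preferring the heavier bin in a tie. Let $\lambda$ be its level.
>
> 1. **Desk $z$ holds the guest $g$ of a position $y$.** If bag $y$ has a due step, perform it. Otherwise append $g$ to bag $y$, which unlocks $y$.
> 2. **Desk $z$ holds a free job $j$ with $R(j)<8\lambda$.** Process $j$ for one step.
> 3. **Desk $z$ holds a free job $j$ with $R(j)\ge8\lambda$.** Let the *target* $y$ be the lowest position of the bin with $v(y)=\lambda$.
>    - (a) If $y$ is unlocked, move $j$ to seat $y$. The previous occupant, if any, moves to desk $z$ and becomes the guest of $y$.
>    - (b) If $y$ is locked, let $j$ and the guest of $y$ exchange desks. Job $j$ remains free.
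> 4. **Desk $z$ is empty.** If bag $z$ has a due step, perform it. Otherwise, if the bag is nonempty, call Drain and place any extracted job on desk $z$. Otherwise move the job on seat $z$ to desk $z$. A job placed on the desk here is free.
>
> Delete $z$ if it now contains no job.

The repetition terminates. To see this, assign each guest to the position it was displaced from, and every other job to the position containing it. Case 3 lowers the assigned position of a job, and no action raises one. Between executions of Case 3, each job can be appended at most once and can become free at most once.

The *public history* lists the actions taken, the jobs retired after each action, and their processing times. By Lemma 3.2(2), an extraction changes the record of the front only if all rear jobs are then retired. The record then grows by $T-\sum_{i\ge2}Y_{g_i}$. Consequently, the public history determines all records, credits and values, as well as the next action. Other information is used only to select the job that a bag step processes.

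**Proposition 3.4.** *The algorithm maintains the following properties.*

1. *Every position has a job on its seat or desk. If its bag is nonempty, its seat is occupied.*
2. *If $g$ is the guest of $y$, then $g$ is on a desk above $y$. Seat $y$ holds the job that displaced $g$, whose $R$-value is at least $8R(g)$. Moreover, $R(g)\ge8R(\text{rear of bag }y)$, so (2) holds.*
3. *The value of a position can decrease only when that position is served.*
4. *If a guest $g$ is on desk $z$, then $R(g)$ is at most the level of $z$.*

*Proof.* A seat or desk becomes empty only when its position is served. A seat is vacated only when its bag is empty, and a bag receives a job only when its seat is occupied. This gives Property 1.

Guests move only to the top desk, so a locked position is never served. Its seat therefore keeps the job that displaced the guest, and Case 3 gives the bound on that job's $R$-value. When $g$ itself took seat $y$, it satisfied $R(g)\ge8R(G_y)$. Since then, only the previous occupant can have been appended to bag $y$. The present rear is therefore a subset of that earlier set $G_y$, with unchanged records. This gives Property 2.

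Suppose $y$ is not served. While it is unlocked, its bag is untouched. While it is locked, its value is constant. Seating a job $j$ raises the value to $R(j)$, and unlocking only enlarges $G_y$. This gives Property 3.

Finally, when $g$ arrived on desk $z$, the target $y$ satisfied $R(g)\le v(y)=\lambda$. No lower position of the bin has been served since. Property 4 follows from Property 3. ∎

### 3.3 Analysis

Fix a time $t$, and consider the state just after the releases at $t$. Let $H$ be the maximum height of a position, or zero if there is none. Write $Q^*=Q^*(t)$. The main lemma compares this height with the benchmark.

**Lemma 3.5.** $\mathbb E[H]\le1024\,\mathbb E[w(Q^*)]$.

We also need two facts about bags, proved in Appendix A. Both hold conditioned on any public history of positive probability.

**Lemma 3.6.** *The recorded volumes of the jobs on seats and desks have their nominal laws, independently of each other and of the jobs in bags. For each bag, any event determined by the recorded volumes of its rear has at most twice its nominal probability.*

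**Lemma 3.7.** *Each bag contains at most $17$ unfinished jobs in expectation.*

*Proof of Theorem 3.1.* Condition on the public history, which determines $H$. By Lemma 3.7, each position has at most $19$ pending jobs in expectation. Each bin therefore has expected pending weight at most $19H$, and there are at most $\log_2W+2$ bins.

For the bound in terms of $n$, note that bins of weight above $H$ are empty. Jobs of weight at most $H/n$ weigh at most $H$ in total, and at most $\log_2n+1$ bins remain. Lemma 3.5 now gives the bound at time $t$. Summing over $t$ gives the competitive ratio. ∎

The rest of the section proves Lemma 3.5. Until its final proof, we fix the processing times and the random choices of the benchmark.

#### The benchmark's pending jobs

A *moment* is a state between consecutive releases or actions, from the initial empty state to the state fixed above. For a released job $j$, define:

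- $a_j$, the smallest value of the maximum height over all moments after the release of $j$;
- $\rho_j$, the largest level at any service of the bin of $j$ after its release, or zero if there is no such service.

Within each bin, let $f(y)=\min_{y'\le y}v(y')$ at time $t$. Set $f(y)=0$ if position $y$ does not exist.

**Observation 3.8.** *In the bin of $j$, if $yw_j<a_j$, then $\rho_j\le f(y)$.*

*Proof.* After the release of $j$, only positions of height at least $a_j$ are served. At any such service of its bin, positions $1,\dots,y$ lie below the served position, so their values are at least its level. These values do not decrease afterwards, by Proposition 3.4(3). ∎

For $j\in Q^*$, define checkpoints
$$d_0=e_j^*(t),\qquad d_{k+1}=d_k+R_j(d_k).$$
Let $n_j\ge1$ be the first index with $d_{n_j}\ge p_j$.

**Proposition 3.9.** *For every $j\in Q^*$, we have $e_j(t)-e_j^*(t)\le9n_j\rho_j$.*

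*Proof.* By Proposition 3.4(4), every job appended in this bin after the release of $j$ has $R$-value at most $\rho_j$. By Lemma 3.2(3), one stay in a bag gives $j$ at most $\rho_j$ units.

Fix one of the $n_j$ intervals $(d_k,d_{k+1}]$ of processing of $j$. Consider the first occasion, if any, on which $j$ is appended or processed as a free job while its elapsed time $e$ lies in $[d_k,d_{k+1})$. Then
$$d_{k+1}-e\le R_j(e)\le8\rho_j.$$
All earlier units of this interval were processed during a single stay in a bag. If there is no such occasion, this is true of all its processed units. Thus the algorithm processes at most $9\rho_j$ units of each interval. ∎

#### The volume above a bar

Fix a *bar* $x\in[0,H)$. A position is *low* if its height is at most $x$, and *high* otherwise. Let $s$ be the last moment at which no high position exists. Jobs released after $s$ are *new*, and the others are *old*.

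Only high positions are served after $s$. An old job can reach a high position only as the guest of a low position. Therefore all jobs in high seats and high bags are new, as are all free jobs on high desks. After $s$, old jobs are processed only in flush steps of low bags. Let $D$ be the number of these steps.

Let $S$ be the algorithm's total remaining volume, at time $t$, of the new jobs outside $Q^*$.

**Proposition 3.10.** $\displaystyle S\le D+9\sum_{\text{new }j\in Q^*}n_j\rho_j$.

*Proof.* The event following $s$ is a release, say at time $\sigma$. The algorithm is busy from $\sigma$ to $t$, and no new job is released before $\sigma$. Hence
$$\sum_{\text{new }j}e_j^*(t)\le t-\sigma\le D+\sum_{\text{new }j}e_j(t).$$
For new $j\notin Q^*$, we have $e_j^*(t)=p_j$. Rearrange and apply Proposition 3.9. ∎

We next identify volume that contributes to $S$. For a low position $y$, consider the executions of Case 3 after $s$ that have target $y$ and move the free job to a low seat or desk. If there is one, call the free job of the last such execution the *sponsor* of $y$. Let $\lambda_y$ be the level at that execution.

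The sponsor $j$ is new, and it stays in that seat or desk, unprocessed, until $t$. In particular, different positions have different sponsors. Also,
$$8\lambda_y\le R(j),\qquad \lambda_y\le\rho_j. \tag{3}$$

**Proposition 3.11.** *We have $D\le\frac1{28}\sum_y\lambda_y$, where the sum is over the low positions that have sponsors.*

*Proof.* A flush step of a low bag $y$ after $s$ requires its guest $g$ to be on a high desk. The move that brought $g$ out of the low positions shows that $y$ has a sponsor.

Only one flush is performed while $g$ is the guest. It belongs to a rear job $h$, so by Proposition 3.4(2) it has at most
$$2R(h)/8\le R(g)/32$$
steps. Successive guests of $y$ after $s$ grow in $R$-value by a factor of at least $8$. The last of them has $R$-value at most $\lambda_y$, since the sponsor either displaced it or exchanged desks with it. The total for $y$ is thus at most $\frac87\cdot\frac{\lambda_y}{32}=\frac{\lambda_y}{28}$. ∎

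**Definition 3.12 (reserves).** The *reserves* of the bar $x$ are the following sets:

- $G_y$, with *worth* $f(y)$, for every high position $y$ at time $t$;
- the singleton containing the sponsor of $y$, with worth $\lambda_y$, for every low position $y$ that has one.

Let $A$ be their total worth. A reserve $G$ is *short* if $\sum_{j\in G}Y_j<R(G)$. The bar is *unlucky* if its short reserves have total worth greater than $A/2$.

Reserves are disjoint sets of new jobs. The public history determines them and their worths. Proposition 3.11 gives $D\le A/28$.

The worth of a reserve $G$ is at most $R(G)$. By Lemma 3.2(1), its jobs have received at most $R(G)/7$ units of unrecorded processing. Therefore
$$\text{a reserve that is not short has remaining volume at least } \tfrac67\text{ of its worth}. \tag{4}$$

#### Combining all bars

Define a measure $\nu$ on $[0,H]$, independent of the bar, with the following atoms:

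- mass $w_jn_j$ at $a_j$, for each $j\in Q^*$;
- mass $w$ at $yw$, for each position $y$ in a bin of weight $w$ such that $G_y\cap Q^*\ne\emptyset$.

Since the sets $G_y$ are disjoint, its total mass satisfies
$$|\nu|\le2\sum_{j\in Q^*}w_jn_j. \tag{5}$$

Call a bar $x$ *sparse* if $\nu((x,x'])\le(x'-x)/32$ for all $x'\in(x,H]$. The next statement is a form of Riesz's rising sun lemma.

**Proposition 3.13.** *The sparse bars have Lebesgue measure at least $H-32|\nu|$.*

*Proof.* Let $F(x)=\nu([0,x])-x/32$ and $M(x)=\sup_{x'\in[x,H]}F(x')$. The function $M$ is nonincreasing and $\frac1{32}$-Lipschitz. If $x$ is not sparse, then $F(x)<M(x)$. Since $F$ is right-continuous, $M$ is then constant immediately to the right of $x$. Hence the sparse bars have measure at least
$$32\big(M(0)-M(H)\big)\ge32\big(F(0)-F(H)\big)\ge H-32|\nu|.\qquad∎$$

**Proposition 3.14.** *Every sparse bar is unlucky.*

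*Proof.* Let $x$ be sparse. Note that a job $j$ is new exactly when $a_j>x$. Put
$$X=\sum_{\text{new }j\in Q^*}n_j\rho_j+\sum_{\text{high }y:\ G_y\cap Q^*\ne\emptyset}f(y).$$

We first show that $X\le A/31$. In the bin of weight $w$, regard each job of the first sum as $n_j$ terms equal to $\rho_j$, located at $a_j$. Locate each term $f(y)$ of the second sum at $yw$. Every term accounts for mass $w$ of $\nu$ at its location. By Observation 3.8 and the monotonicity of $f$, a term is at most $f(y')$ whenever $y'w$ is below its location.

Sort the terms of this bin by location. By sparseness, the $k$-th location is at least $x+32kw$. At least $31k$ multiples of $w$ lie strictly between $x$ and that location. We can therefore charge the $k$-th term to the $k$-th block of $31$ indices above the bar, on each of which $f$ is at least that term. Summing over bins gives
$$31X\le\sum_{\text{high }y}f(y)\le A.$$

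Now suppose that $x$ is not unlucky. By (3), the reserves that intersect $Q^*$ have total worth at most $X$. Combining (4) with Propositions 3.10 and 3.11 gives
$$\frac67\Big(\frac A2-X\Big)\le S\le\frac A{28}+9X.$$
The left side is at least $2A/5$, and the right side is at most $A/3$. Thus $A=X=S=0$.

Since $A=0$, no high desk holds a guest of a low position: such a guest would give a sponsor of positive worth. By Proposition 3.4(1), every high position then contains an unfinished new job. Since $S=0$, all these jobs belong to $Q^*$.

A bin of weight $w$ that reaches height $H$ has at least $(H-x)/w$ high positions. Their jobs give $\nu((x,H])\ge H-x$, which contradicts sparseness. ∎

*Proof of Lemma 3.5.* Let $U$ be the Lebesgue measure of the unlucky bars. Propositions 3.13 and 3.14 show that, in every realization,
$$H\le U+32|\nu|. \tag{6}$$

Condition on the public history and fix a bar. By (1) and Lemma 3.6, each reserve is short with probability at most $1/4$. By Markov's inequality, the bar is unlucky with probability at most $1/2$. Integrating over bars gives $\mathbb E[U]\le\mathbb E[H]/2$.

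Next condition instead on the benchmark's own history up to $t$. Each $j\in Q^*$ then has its original distribution conditioned on $p_j>e_j^*(t)$. By (1), the probability that $n_j>k$ is at most $(7/8)^k$, so the expectation of $n_j$ is at most $8$. By (5),
$$\mathbb E|\nu|\le16\,\mathbb E[w(Q^*)].$$

Finally, $H\le n\max_jw_j$, so its expectation is finite. Taking expectations in (6) yields $\mathbb E[H]\le64\,\mathbb E|\nu|\le1024\,\mathbb E[w(Q^*)]$. ∎

## 4 Discussion and Open Problems

The $O(\log W)$ guarantee for weighted flow time holds when exact processing times are replaced by arbitrary independent distributions. We have not optimized the constant. If all processing times are at most $P$, each quantile used by the algorithm can be computed by convolution in time polynomial in $n$ and $P$.

Our analysis assumes that the distributions are known and that processing a job reveals only whether it has finished. It would be useful to handle distributions given by samples, and jobs that emit signals as they run.

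We also leave open whether randomization can approach the $\Omega(\log\log W)$ lower bound of [13] in the stochastic model. Another question is whether a constant ratio can be achieved in polynomial time when all release times and distributions are known in advance.

## A Additional Proofs from Section 3

### A.1 Proof of Lemma 3.2

*Part 2.* Before an extraction, the bag has performed $T$ open steps with an unchanged list. Suppose a rear job is still unfinished. Then each of these steps reduced $e_{g_1}-c_{g_1}$ by one, unless that difference was already zero. The difference started at no more than $T$, so it is now zero. The rear therefore carries all the credit, and $\sum_{i\ge2}Y_{g_i}>T$. The front is unfinished by (C1).

If all rear jobs are finished, their recorded volumes equal their contributions to the credit, so these sum to at most $T$. The front is unfinished by (C2).

*Part 1.* The credit is at most the number of secret steps since the list last had at most one job. By (2), the jobs appended since then grow in $R$-value by factors of at least $8$. Thus
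$$T\le R(g_m)\big(\tfrac18+\tfrac1{64}+\cdots\big)=R(g_m)/7.$$

*Part 3.* Throughout the stay, $e_j-c_j\le T\le\rho/7$. It remains to bound the growth of $c_j$ before $j$ leaves the bag. This record changes only while $j$ is the front. During that period the list cannot shrink, so (C3) increases $c_j$ at most once, by at most $\rho/7$.

No open step occurs while $j$ is alone. While $j$ is the front and another job $h$ is last, there are at most $R(h)/8$ open flush steps and $R(h)/7$ steps of Drain. These jobs $h$ grow in $R$-value by factors of at least $8$. The total processing of $j$ is therefore at most
$$\frac{2\rho}7+\Big(\frac18+\frac17\Big)\frac{8\rho}7<\rho.\qquad∎$$

### A.2 Proof of Lemma 3.6

Fix a public history. We first describe the processing times that produce it, and then discard redundant conditions.

**The conditions.** A vector of processing times produces this history if and only if:

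- (i) every retired job has its disclosed processing time;
- (ii) every other released job has $p_j>c_j$, where $c_j$ is its current record;
- (iii) for every moment $u$ and every bag with a nonempty list $L(u)$,
$$\sum_{g\in L(u)}\big(p_g-c_g(u)\big)>T(u). \tag{7}$$

These conditions are clearly necessary. Sufficiency follows by induction over the actions. Conditions (i) and (ii) determine every completion test for a free job and every test of (C1). A positive test of (C2) is determined by (i). A negative test is determined by the next inequality (7), or by (ii) if (C3) follows. By Lemma 3.2(2), this also covers the test after an extraction.

**Inequalities involving an extracted job are redundant.** Consider (7) at a moment $u$, and suppose some job of $L(u)$ is later extracted. Let $g$ be the first such job.

Suppose first that no other job of $L(u)$ remains in the bag after that extraction and its cleanup. All these other jobs have then been retired. Given (i), inequality (7) reads
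$$p_g>c_g(u)+T(u)-\sum_{h\in L(u)\setminus\{g\}}Y_h(u),$$
with a known right side. In any run producing this history, each $h$ contributes at most $Y_h(u)$ to the credit. The right side is thus at most $e_g(u)$, which is at most the record of $g$ after its extraction. Hence (ii) implies the inequality.

Suppose instead that another job of $L(u)$ remains. The list then had at least two jobs from $u$ until the extraction, so $T(u)\le T$, where $T$ is the credit at the extraction. Consider the $T$ steps of Drain that led to it.

- If $u$ precedes all these steps, the record of $g$ has grown by at least $T$ since $u$. Then (i) and (ii) imply (7).
- Otherwise, the list and the credit at $u$ are those just before the extraction. Then (7) follows from (ii) and the inequality at the moment just after the extraction.

In every case the inequality follows from (i), (ii) and inequalities at strictly later moments. We may therefore discard all inequalities of this kind.

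Each remaining inequality involves only retired jobs and jobs currently in a single bag. Since the processing times are independent, this proves the first assertion of the lemma. It also shows that the conditional law within a bag is the nominal law conditioned on that bag's remaining inequalities.

**The rear of a bag.** Let the current list be $(g_1,\dots,g_m)$, and condition also on $p_{g_1}$. A remaining inequality that involves a current rear job comes from a moment $u$ at which the last job was some $g_l$ with $l\ge2$. By Lemma 3.2(1), $T(u)<R(g_l)$. The inequality therefore holds whenever $Y_{g_l}\ge R(g_l)$.

If $l\le m-2$, the inequality already follows from (i) and (ii). Indeed, the flush of $g_{l+1}$ was completed before $g_{l+2}$ was appended. It was not cancelled, because $g_l$ is still in the rear. By (2), it included at least $R(g_l)>T(u)$ open steps. All of them advanced the records of jobs ahead of $g_l$, and these jobs belong to $L(u)$.

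The event on which the rear is conditioned thus contains
$$\{Y_{g_l}\ge R(g_l)\text{ for every }l\in\{m-1,m\}\text{ with }l\ge2\}.$$
By (1), this event has nominal probability at least $(7/8)^2>1/2$. Conditioning therefore multiplies any probability by at most two. Averaging over $p_{g_1}$ completes the proof. ∎

### A.3 Proof of Lemma 3.7

Let the list be $(g_1,\dots,g_m)$. We may assume $m\ge4$. Write $Y_i=Y_{g_i}$ and $b_i=b_{g_i}$. The public history determines the numbers $b_i$.

For $2\le i\le m-2$, the flush of $g_{i+1}$ has been completed. Its secret steps gave priority to $g_i,g_{i-1},\dots$, in this order. Hence $g_j$ is finished if $Y_j+\dots+Y_i\le b_{i+1}$, where $2\le j\le i$. By (2),
$$b_{i+1}\ge R(\{g_2,\dots,g_i\}). \tag{8}$$

For $2\le j\le k\le m-2$, call $j$ a *$k$-survivor* if
$$Y_j+\dots+Y_i>b_{i+1}\quad\text{for all }i\in[j,k].$$
Let $K_k$ be the expected number of $k$-survivors under the nominal law, with $K_1=0$. We prove $K_k\le7$ by induction.

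If a $k$-survivor exists, then $Y_2+\dots+Y_k>b_{k+1}$. By (1) and (8), this has probability at most $7/8$.

The event that $j$ is the largest $k$-survivor depends only on $Y_j,\dots,Y_k$. Every smaller $k$-survivor is a $(j-1)$-survivor, and the number of those depends only on $Y_2,\dots,Y_{j-1}$. By independence,
$$K_k\le\sum_{j=2}^k\Pr[j\text{ is the largest }k\text{-survivor}]\,(1+K_{j-1})\le\tfrac78\cdot8=7.$$

Apart from $g_1$, $g_{m-1}$ and $g_m$, the index of every unfinished job is an $(m-2)$-survivor. By Lemma 3.6, the conditional expected number of unfinished jobs is at most $3+2\cdot7=17$. ∎

## B Lower Bound for the Gittins Policy

With unit weights, the Gittins policy processes a job of minimum *rank*. If $Y$ is the remaining processing time of a job, conditioned on its elapsed time, its rank is
$$\inf_{\Delta\ge1}\frac{\mathbb E[\min\{Y,\Delta\}]}{\Pr[Y\le\Delta]}.$$

**Theorem B.1.** *The Gittins policy has an unbounded competitive ratio, even with unit weights and distributions supported on at most two values within a factor of three.*

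*Proof.* Fix $k\ge2$. Let $M=2k$ and $\ell_i=2M^{k-i}$ for $0\le i\le k$. Release job $0$ at time $0$ with processing time $\ell_0$. For $1\le i\le k$, release job $i$ at time $\ell_0-\ell_{i-1}$, with
$$p_i=\begin{cases}(1-1/M)\,\ell_{i-1}&\text{with probability }1-2/M,\\ 2\ell_{i-1}&\text{with probability }2/M.\end{cases}$$
The initial rank of job $i$ is
$$\ell_{i-1}\cdot\min\Big\{\frac{1-1/M}{1-2/M},\ 1+\frac1M+\frac2{M^2}\Big\}>\ell_{i-1}.$$
The rank of job $0$ is its remaining volume. The Gittins policy therefore processes only job $0$ until time $\ell_0-2$.

Starting then, release a job of processing time $1$ in each of $B$ consecutive steps. The Gittins policy processes these jobs immediately and has $k+2$ pending jobs throughout.

Another policy processes job $i$ during $[\ell_0-\ell_{i-1},\ell_0-\ell_i)$, completing it with probability $1-2/M$. It then processes the unit jobs as they arrive. During those $B$ steps, it has $2+2k/M=3$ pending jobs in expectation. Its expected cost at all other times is bounded independently of $B$. Letting $B\to\infty$ shows that the ratio is at least $(k+2)/3$, and $k$ is arbitrary. ∎
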